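# Trace Moments for Quantum Spins with Gaussian Couplings and the Spin-Glass Phase of the Random Heisenberg Magnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ quantum spins coupled in pairs by independent Gaussian variables of variance $1/N$. Our main result is that the Heisenberg model of this type has spin-glass order at low temperature for every spin $S$, including $S=\frac12$. The order parameter stays bounded away from zero as the temperature vanishes. This confirms a 1980 prediction of Bray and Moore, and shows that the $\mathrm{SU}(2)$ Sachdev–Ye model is not a spin liquid. The proof expands products of traces of ordered exponentials into paired jumps, and derives from this an infrared bound that does not require spatial reflection positivity. The same bound gives order in the random XY model, and in the transverse-field Sherrington–Kirkpatrick model for all fields below $9\pi^2/64$.

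## 1. Introduction

### 1.1. General Setup and Main Result

Let $J$ be a symmetric $N\times N$ matrix with zero diagonal, whose entries above the diagonal are independent centered Gaussians of variance $1/N$. Let $S_i=(S_i^1,S_i^2,S_i^3)$, $1\le i\le N$, be spin operators of spin $S\in\{\frac12,1,\frac32,\ldots\}$. The random Heisenberg magnet is the Hamiltonian
$$H=-\sum_{i<j}J_{ij}\,S_i\cdot S_j. \tag{1.1}$$
We write $\langle\cdot\rangle$ for its Gibbs state at inverse temperature $\beta$, and $\mathbf E$ for the average over $J$. Spin-glass order is measured by the Edwards–Anderson parameter
$$q_N(\beta)=\mathbf E\big[\langle S_1\cdot S_2\rangle^2\big].$$

**Problem 1.1.** Is $\liminf_Nq_N(\beta)>0$ at low temperature for every $S$, and in particular for $S=\frac12$?

Our main result, **Theorem 3.2**, gives a positive answer. It implies that
$$\liminf_{\beta\to\infty}\ \liminf_{N\to\infty}\ q_N(\beta)\ \ge\ \frac1{27}\Big(S(S+1)-\frac{841}{150\pi^2}\Big)^2>0.$$
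It also shows that $\langle S_i\cdot S_j\rangle$ varies by an amount of order one from pair to pair, so the order is not merely ferromagnetic. Since $q_N(\beta)\to0$ for small $\beta$ (**Proposition 3.4**), the model has a phase transition.

### 1.2. Motivation and Application

#### 1.2.1. Motivation: Spin Glass or Spin Liquid

Bray and Moore [4] argued by the replica method that (1.1) freezes for every $S$. Sachdev and Ye [23] then replaced $\mathrm{SU}(2)$ by $\mathrm{SU}(M)$. For $M\to\infty$ and small spin they found a gapless liquid with no order, which is the origin of the Sachdev–Ye–Kitaev (SYK) model. This raised the question of whether quantum fluctuations also destroy the order for $M=2$ and $S=\frac12$. Expansions in $1/M$ [10] and numerical studies [11, 24, 13] favor a glass. To our knowledge there was no proof.

#### 1.2.2. Application: Transverse Fields and Planar Spins

For the Sherrington–Kirkpatrick model in a transverse field $\Gamma$, Leschke, Manai, Ruder and Warzel [15] proved order when the temperature and the field are small. Numerically, the zero-temperature transition is near $\Gamma=1.5$ [28]. In **Theorem 3.3** we obtain order for every $\Gamma<9\pi^2/64\approx1.388$. The same theorem covers the random XY model for every $S$.

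### 1.3. Proof Method and Past Results

#### 1.3.1. Difficulty: No Positive Path Measure and No Small Parameter

The transverse-field model has a Feynman–Kac representation with positive weights. This underlies the results on its free energy [5, 1, 16, 19]. In (1.1), the random terms do not commute and have both signs, and no such representation is known.

The argument of [15] avoids paths, but it needs weak quantum fluctuations, and (1.1) has no small parameter at $S=\frac12$. For non-random antiferromagnets, small spins are handled by infrared bounds [7, 6, 14]. These come from spatial reflection positivity, which the disorder destroys.

#### 1.3.2. An Infrared Bound via Paired Jumps

We use the method of Gaudreau Lamarre [9], who computed trace moments of Schrödinger semigroups with matrix white noise. In [9], the off-diagonal noise in an ordered exponential is expanded into jumps, several traces are joined into one concatenated path, and Isserlis' theorem pairs the jumps. Noncommutativity survives only in a weight of modulus at most one, so the pairs are dominated by a Poisson series.

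We apply this scheme to the couplings of a single spin, along paths that run in both real and imaginary time. The proof has three stages.

- The second trace moment and a cancellation between jumps show that distinct spins asymptotically commute at all real times, at every temperature.
- It follows that a response transmitted along a path of $k$ couplings is a product of $k+1$ local susceptibilities. Comparing this with positivity, we find that a mode with eigenvalue $\lambda$ of $J$ has dynamical susceptibility at most $1/(2-\lambda)$ per component.
- This bound limits the spectral weight at nonzero frequencies. A sum rule then forces an atom at frequency zero, and the atom implies order.

#### 1.3.3. Past Results

The last stage follows Dyson, Lieb and Simon [6]. The use of an energy sum rule to reach spin $\frac12$ is due to Kennedy, Lieb and Shastry [14]. The identity relating $q_N$ to the energy is used in [2, 15].

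The resolvent form of the mode susceptibility, and the criterion that the local susceptibility equals one at the transition, are known in physics [4, 20, 27]. We also borrow the cancellation between forward and backward time paths from Schwinger [22], and the link between Chebyshev polynomials and non-backtracking paths from random matrix theory [25]. Theorem 2.4 is a bound in the spirit of Lieb and Robinson [17]; see [18] for the SYK model at infinite temperature. Proposition 5.1 is of de Finetti type [26].

The closest recent works on noncommuting Gaussian Hamiltonians concern the SYK model. Its free energy was computed at high temperature in [8] and at all temperatures by He [12], who proves an imaginary-time factorization using auxiliary fermions. Schmidhuber and Zlokapa [21] develop a cavity method for that model. For SYK the quenched and annealed free energies agree, whereas here we must work in the quenched state of a glass.

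### 1.4. Free Energy and Finer Structure

We always take $N\to\infty$ at fixed $\beta$, and our temperature thresholds are far from sharp. We do not address the following.

**Problem 1.2.** Find the limiting free energy and the overlap distribution of (1.1). Decide whether order persists for every $\mathrm{SU}(M)$ with $M<\infty$.

### 1.5. Organization

Sections 2 and 3 state the results. Sections 4–7 prove them in the same order.

## 2. Main Results Part 1. Trace Moments and Locality

### 2.1. The Models

**Assumption 2.1.** Fix $\beta>0$ and Hermitian matrices $D,S^1,\ldots,S^n$ of a common size, with $\mathrm{Tr}[e^{-\beta D}S^a]=0$ for all $a$. A subscript $i$ denotes the copy acting on site $i$. For an edge $e=\{i,j\}$ and a set $\Lambda\subset\{1,\ldots,N\}$, put
$$A_e=\sum_{a=1}^nS_i^aS_j^a,\qquad H_\Lambda=\sum_{i=1}^ND_i-\sum_{e\subset\Lambda}J_eA_e,\qquad Z_\Lambda=\mathrm{Tr}[e^{-\beta H_\Lambda}].$$
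We omit $\Lambda$ when it contains all sites, and we set $q_N(\beta)=\mathbf E[\langle A_{12}\rangle^2]$.

The Heisenberg and XY models have $D=0$ and use three and two spin components, respectively. The transverse-field model has $n=1$, $S^1=\sigma^z$ and $D=-\Gamma\sigma^x$ with $\Gamma>0$.

Throughout, $X(t)=e^{\mathrm itH}Xe^{-\mathrm itH}$ and $\omega_N=\mathbf E\langle\cdot\rangle$. Constants $C$ do not depend on $N$. Diagonalizing $H$ shows that for every operator $X$ there is a positive measure $\nu_X$ such that
$$\langle X^\dagger(t)X\rangle=\int e^{-\mathrm itE}\nu_X(dE),\qquad \langle XX^\dagger(t)\rangle=\int e^{-\mathrm itE}e^{-\beta E}\nu_X(dE). \tag{2.1}$$
If $X$ is Hermitian, then $\nu_X(-dE)=e^{-\beta E}\nu_X(dE)$.

Let $\varrho(d\lambda)=\frac1{2\pi}\sqrt{4-\lambda^2}\,d\lambda$ on $[-2,2]$. We use two standard facts on Wigner matrices [3, Chapter 2]:

- $N^{-1}\mathbf E\,\mathrm{Tr}[p(J)]\to\int p\,d\varrho$ for every polynomial $p$;
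- $\|J\|\to2$ in probability, and every moment of $\|J\|$ is bounded in $N$.

### 2.2. Trace Moment Formula

**Definition 2.2.** A *contour* of length $L$ is a path $\zeta:[0,L]\to\mathbb C$ from $0$ to $\beta$, made of finitely many segments on which $\zeta'\in\{1,\mathrm i,-\mathrm i\}$. A *marking* $W$ is a list of deterministic operators $X_1,\ldots,X_l$ placed at parameters $u_1\le\cdots\le u_l$. We set
$$[W]_\Lambda=\mathrm{Tr}\Big[e^{-\zeta(u_1)H_\Lambda}X_1e^{-(\zeta(u_2)-\zeta(u_1))H_\Lambda}X_2\cdots X_le^{-(\beta-\zeta(u_l))H_\Lambda}\Big],\qquad \langle W\rangle_\Lambda=\frac{[W]_\Lambda}{Z_\Lambda}.$$
The marking is *elementary* if each $X_j$ acts on one site and has norm at most one.

The increments of $\zeta$ have nonnegative real parts with sum $\beta$. Hölder's inequality for Schatten norms therefore gives
$$|\langle W\rangle_\Lambda|\le\textstyle\prod_j\|X_j\|. \tag{2.2}$$

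**Proposition 2.3.** Let $\Lambda'\subset\Lambda$, and let $\mathcal E$ be the set of edges contained in $\Lambda$ but not in $\Lambda'$. Take marked contours $W^1,\ldots,W^r$, and join their parameter intervals into one interval $[0,L]$.

Given $\mathbf e\in\mathcal E^k$ and $\mathbf u\in[0,L]^{2k}$, add the mark $A_{e_l}$ at both $u_{2l-1}$ and $u_{2l}$, for each $l\le k$. Call the new marks *jumps*, and denote the resulting markings by $W^p(\mathbf e,\mathbf u)$. Then $Z_\Lambda\ge Z_{\Lambda'}$, and
$$\mathbf E_{\mathcal E}\prod_{p=1}^r\frac{[W^p]_\Lambda}{Z_{\Lambda'}}=\sum_{k\ge0}\frac1{k!\,(2N)^k}\sum_{\mathbf e\in\mathcal E^k}\int_{[0,L]^{2k}}\prod_{p=1}^r\langle W^p(\mathbf e,\mathbf u)\rangle_{\Lambda'}\prod_{l=1}^{2k}\zeta'(u_l)\,d\mathbf u, \tag{2.3}$$
where $\mathbf E_{\mathcal E}$ averages over $(J_e)_{e\in\mathcal E}$. Any factor may be conjugated on both sides, together with the velocities $\zeta'$ on its interval.

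### 2.3. Locality

**Theorem 2.4.** For every $L$ there is a constant $C$ with the following property. Let $W$ be an elementary marking of a contour of length at most $L$. Let $X$ and $Y$ be one-site operators of norm at most one on different sites, and let $|t|\le L$. If $W^+$ is obtained by inserting the commutator $[X,Y(t)]$ anywhere in $W$, then
$$\mathbf E\big[|\langle W^+\rangle|^2\big]\le C/N.$$

## 3. Main Results Part 2. Infrared Bound and Spin-Glass Order

Let $v$ run over a real orthonormal eigenbasis of $J$, with eigenvalues $\lambda_v$. Put $S_v^a=\sum_iv_iS_i^a$. For $z>0$, the dynamical susceptibility of the mode $v$ is
$$\chi_v(z)=\sum_{a=1}^n\int_0^\infty e^{-zt}\,\mathrm i\big\langle[S_v^a(t),S_v^a]\big\rangle\,dt.$$

**Theorem 3.1.** Under Assumption 2.1, for every $z>0$ and every polynomial $p$ that is nonnegative on $[-2,2]$,
$$\limsup_{N\to\infty}\ \mathbf E\Big[\frac1N\sum_vp(\lambda_v)\chi_v(z)\Big]\le n\int\frac{p(\lambda)}{2-\lambda}\,\varrho(d\lambda).$$

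**Theorem 3.2.** Consider the Heisenberg model (1.1), and let $\kappa_S=S(S+1)-\frac{841}{150\pi^2}$, so that $\kappa_S>0.18$. For every $\beta>0$,
$$\liminf_{N\to\infty}q_N(\beta)\ge\frac1{27}\Big(\kappa_S-\frac{27}{4\beta}\Big)_+^2-\frac{2S(S+1)}\beta. \tag{3.1}$$
Moreover, let $\bar S=N^{-1}\sum_iS_i$. There are $\beta_S,\delta_S>0$ such that
$$\liminf_{N\to\infty}\ \mathbf E\Big[\big(\langle S_1\cdot S_2\rangle-\langle\bar S^2\rangle\big)^2\Big]\ge\delta_S\qquad\text{for all }\beta\ge\beta_S. \tag{3.2}$$

Since $\langle\bar S^2\rangle$ is the mean of $\langle S_i\cdot S_j\rangle$ over all pairs, (3.2) bounds the expected variance of the correlations within one sample.

**Theorem 3.3.** For the XY model of spin $S$,
$$\liminf_{N\to\infty}q_N(\beta)\ge\frac1{18}\Big(S-\frac{841}{450\pi^2}-\frac9{2\beta}\Big)_+^2-\frac{2S(S+1)}\beta.$$
For the transverse-field model,
$$\liminf_{N\to\infty}q_N(\beta)\ge\Big(1-\frac{8\sqrt\Gamma}{3\pi}-\frac1\beta\Big)_+^2-\frac2\beta.$$

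**Proposition 3.4.** In each of the three models, $q_N(\beta)\le C/N$ for all sufficiently small $\beta$.

## 4. Proofs of Proposition 2.3 and Theorem 2.4: Paired Jumps

### 4.1. Proof of Proposition 2.3

Each $e\in\mathcal E$ has an endpoint that is decoupled in $H_{\Lambda'}$. Hence $\langle A_e\rangle_{\Lambda'}=0$ by Assumption 2.1. The Peierls–Bogoliubov inequality gives
$$\log Z_\Lambda\ge\log Z_{\Lambda'}-\beta\langle H_\Lambda-H_{\Lambda'}\rangle_{\Lambda'}=\log Z_{\Lambda'}.$$

Next, expand every exponential in its Dyson series around $H_{\Lambda'}$, and multiply the $r$ traces. The term of order $m$ is
$$\frac1{m!}\sum_{e_1,\ldots,e_m\in\mathcal E}J_{e_1}\cdots J_{e_m}\int_{[0,L]^m}\prod_p\langle\widetilde W^p\rangle_{\Lambda'}\prod_l\zeta'(u_l)\,d\mathbf u,$$
where the markings $\widetilde W^p$ carry the extra marks $A_{e_l}$ at $u_l$. By (2.2), the series is dominated by $C\exp(CL\sum_e|J_e|)$, so we may average term by term.

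By Isserlis' theorem, the odd terms vanish and the term $m=2k$ is a sum over $(2k-1)!!$ pairings. All pairings contribute equally, and each pair has variance $1/N$. Since $(2k-1)!!/(2k)!=1/(2^kk!)$, we obtain (2.3). Conjugation does not affect the argument because the $J_e$ are real. ∎

### 4.2. Proof of Theorem 2.4

#### Step 1. Folds

Assume that $Y$ acts on site $1$. Inserting $Y(t)$ amounts to adding a *fold* to the contour: two vertical segments of length $|t|$ in opposite directions, with $Y$ at their common endpoint $u_0$. We fix this longer contour.

Let $0\le s\le|t|$, and let $X$ have norm at most one and act on a site $i\ne1$. Let $W$ be an elementary marking with no mark in the window $(u_0-s,u_0+s)$. Define
$$\Delta_\Lambda(s,X,W)=\big\langle W,(X,u_0-s),(Y,u_0)\big\rangle_\Lambda-\big\langle W,(Y,u_0),(X,u_0+s)\big\rangle_\Lambda. \tag{4.1}$$
In case of ties, $X$ is placed next to $Y$.

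Let $\varepsilon(s)$ be the supremum of $\mathbf E|\Delta_\Lambda(s',X,W)|^2$ over $s'\le s$ and over all $\Lambda,i,X,W$. This function is nondecreasing and at most $4$. By Gronwall's lemma, it suffices to prove
$$\varepsilon(s)\le C\int_0^s\varepsilon(s')\,ds'+\frac CN. \tag{4.2}$$

#### Step 2. The Second Moment

If $i\notin\Lambda$, then (4.1) vanishes. Otherwise take $\Lambda'=\Lambda\setminus\{i\}$. Since $Z_\Lambda\ge Z_{\Lambda'}$, Proposition 2.3 with two contours gives
$$\mathbf E|\Delta_\Lambda(s,X,W)|^2\le\sum_{k\ge0}\frac1{k!\,(2N)^k}\sum_{j_1,\ldots,j_k\in\Lambda'}\int\mathbf E\big[\Phi_1\overline{\Phi_2}\big]\,d\mathbf u. \tag{4.3}$$
Here the $l$-th pair of jumps lies on the edge $\{i,j_l\}$. The factor $\Phi_p$ is the difference (4.1) for $\Lambda'$ with the jumps of the $p$-th contour added, multiplied by their velocities.

#### Step 3. Cancellation

Suppose that the window of the $p$-th contour contains no jump. Then $\Phi_p=0$, because the evolution of $Y$ under $H_{\Lambda'}$ does not involve site $i$.

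Otherwise consider the jump nearest to $u_0$. Let $s_p<s$ be its distance to $u_0$, and let $\{i,j\}$ be its edge. Reflecting this jump about $u_0$ preserves Lebesgue measure, reverses its velocity, and leaves the other factor $\Phi$ unchanged. We may therefore replace each $\Phi_p$ in (4.3) by its average over the reflection.

In this average the jump and $Y$ appear through a commutator. If $Y'$ denotes the evolution of $Y$ under $H_{\Lambda'}$ for time $\pm s_p$, that commutator is
$$[A_{ij},Y']=\sum_aS_i^a\,[S_j^a,Y'].$$
For $j\ne1$, the averaged $\Phi_p$ is thus a linear combination of quantities $\Delta_{\Lambda'}(s_p,\cdot,\cdot)$, with coefficients of total size at most $C^k$. Indeed, $X$, $S_i^a$ and the remaining jumps all lie outside the smaller open window, and they become part of the new marking.

Consequently the integrand in (4.3) is at most $C^k(\varepsilon(s_1)+\varepsilon(s_2))$ when no $j_l$ equals $1$. It is always at most $C^k$, and at most $kN^{k-1}$ sequences contain a $j_l$ equal to $1$.

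Let $d_l$ be the distance of the $l$-th jump from the tip of the fold on its contour. Then
$$\varepsilon(s_1)+\varepsilon(s_2)\le\sum_{l\le2k}\varepsilon(d_l)\mathbf 1_{\{d_l<s\}}.$$
So the $k$-th term of (4.3) is at most $\frac{C^k}{k!}\big(\int_0^s\varepsilon+\frac1N\big)$. Summing over $k$ proves (4.2). ∎

## 5. Proof of Theorem 3.1: Infrared Bound

### 5.1. Proof Outline

Set $S^0=1$, and define the site averages
$$\mathbf Q^{ab}(t,s)=\frac1N\sum_iS_i^a(t)S_i^b(s),\qquad0\le a,b\le n.$$
We first show that they become classical random variables. We write $\mathbb E$ for the expectation in the limit.

**Proposition 5.1.** Every sequence of values of $N$ tending to infinity has a subsequence along which
$$\omega_N\Big(\prod_l\mathbf Q^{a_lb_l}(t_l,s_l)\Big)\to\mathbb E\prod_lQ^{a_lb_l}(t_l-s_l)$$
for all finite products. Here $Q$ is a random positive-definite matrix function on $\mathbb R$, bounded and Lipschitz with deterministic constants.

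We work along such a subsequence. For $1\le a,b\le n$, define the real random matrices
$$R^{ab}(t)=\mathrm i\big(Q^{ab}(t)-Q^{ba}(-t)\big)=-2\,\mathrm{Im}\,Q^{ab}(t),\qquad\chi(z)=\int_0^\infty e^{-zt}R(t)\,dt.$$
Let $U_k$ be the monic orthonormal polynomials of $\varrho$. For $\lambda\in[-2,2]$ and $|w|<1$, they satisfy
$$|U_k(\lambda)|\le k+1,\qquad\sum_{k\ge0}U_k(\lambda)w^{k+1}=\frac w{1-\lambda w+w^2}. \tag{5.1}$$
For a polynomial $p=\sum_kp_kU_k$, put $\mathcal L_z(p)=\sum_kp_k\,\chi(z)^{k+1}$.

**Proposition 5.2.** Let $P=F(\mathbf Q)$ be a polynomial in finitely many site averages. For every polynomial $p$ and every $z>0$,
$$\int_0^\infty e^{-zt}\,\mathbf E\Big[\frac1N\sum_{i,j}p(J)_{ij}\big\langle P\,\mathrm i[S_i^a(t),S_j^b]\big\rangle\Big]dt\ \to\ \mathbb E\big[F(Q)\,\mathcal L_z(p)^{ab}\big].$$

**Proposition 5.3.** Fix $z>0$. Almost surely, $u^{\mathsf T}\mathcal L_z(p)u\ge0$ for all $u\in\mathbb R^n$ and all polynomials $p$ that are nonnegative on $[-2,2]$.

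We now deduce the theorem. Fix an outcome for which Proposition 5.3 holds, and write $\chi=\chi(z)$. Taking $p=k+1\pm U_k$ gives
$$|\mathrm{Tr}[\chi^{k+1}]|\le(k+1)\mathrm{Tr}[\chi].$$
So the series $\sum_k\mathrm{Tr}[\chi^k]w^k$ converges for $|w|<1$. Its sum has a pole at the inverse of each nonzero eigenvalue of $\chi$. Therefore
$$\text{every eigenvalue $\gamma$ of $\chi(z)$ satisfies }|\gamma|\le1. \tag{5.2}$$

Let $0<r<1$. By (5.1),
$$\sum_k(k+1)r^{k+1}U_k(\lambda)=\frac{r(1-r^2)}{(1-\lambda r+r^2)^2}>0.$$
The convergence is uniform, so the partial sums are eventually positive on $[-2,2]$. By Proposition 5.3 and (5.2), the real matrix
$$\sum_k(k+1)(r\chi)^{k+1}=r\chi(1-r\chi)^{-2}$$
has a nonnegative symmetric part. Its eigenvalues therefore have nonnegative real parts.

For $\gamma\ne0$, put $y=r\gamma+(r\gamma)^{-1}$. The corresponding eigenvalue is $1/(y-2)$, so $\mathrm{Re}\,y\ge2$. If $p\ge0$ on $[-2,2]$, then (5.1) gives
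$$\mathrm{Re}\sum_kp_k(r\gamma)^{k+1}=\mathrm{Re}\int\frac{p(\lambda)}{y-\lambda}\,\varrho(d\lambda)\le\int\frac{p(\lambda)}{2-\lambda}\,\varrho(d\lambda).$$
Summing over the eigenvalues and letting $r\to1$, we obtain
$$\mathrm{Tr}[\mathcal L_z(p)]\le n\int\frac{p(\lambda)}{2-\lambda}\,\varrho(d\lambda). \tag{5.3}$$
Theorem 3.1 follows from (5.3) and Proposition 5.2 with $P=1$. ∎

The proofs of the three propositions use the following terminology. A *word* is a product of one-site operators evolved to real times. An operator is *negligible* if it is a linear combination, or an integral, of terms
$$O\,[X(t),Y(s)]\,O',$$
where $O,O'$ are words and $X,Y$ act on different sites. The lengths, times, norms and total weight must be bounded uniformly in $N$.

Negligible operators are stable under adjoints and under multiplication by words. Up to a constant, every word is an elementary marking of a contour of bounded length. By Theorem 2.4, the Gibbs expectation of a negligible operator is $O(N^{-1/2})$ in $L^2$. This remains true when a bounded number of marks $A_e$ are added at imaginary times.

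### 5.2. Proof of Proposition 5.1

Let $h_i^b=\sum_jJ_{ij}S_j^b$. This operator commutes with site $i$, and $\sum_i(h_i^b)^2\le CN\|J\|^2$. The time derivative of a spin is
$$\dot S_i^a=\mathrm i[D_i,S_i^a]-\mathrm i\sum_b[S_i^b,S_i^a]\,h_i^b.$$
Hence
$$\sum_i(\dot S_i^a)^2\le CN(1+\|J\|^2). \tag{5.4}$$
By the operator Cauchy–Schwarz inequality, the site averages are bounded and $C(1+\|J\|)$-Lipschitz in norm. The Arzelà–Ascoli theorem gives a subsequence along which all their joint moments converge.

The family of site averages is closed under adjoints. The commutator of two of them is negligible, up to a term of norm $O(1/N)$. So the limiting moments define a state on a commutative $*$-algebra with bounded generators. By the spectral theorem, they are the moments of a bounded random kernel $Q^{ab}(t,s)$, first defined at rational times.

If $X\ge0$ on the event $\{\|J\|\le3\}$, then $\liminf\omega_N(P^\dagger XP)\ge0$ for all polynomials $P,X$ in the site averages. Such operator inequalities therefore hold almost surely in the limit. Thus the kernel is positive-definite and Lipschitz, and it extends to real times.

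It remains to prove translation invariance. Let $X=\mathbf Q^{ab}(t,s)$. The functions $\omega_N(X^\dagger(u)X)$ and $\omega_N(XX^\dagger(u))$ of $u$ have the same continuous limit. By (2.1) and Lévy's continuity theorem, $\mathbf E\nu_X$ and $e^{-\beta E}\mathbf E\nu_X$ have the same weak limit $\nu$.

Hence $(1-e^{-\beta E})\nu=0$, so $\nu$ is concentrated at zero and the limiting function is constant. Since $\omega_N$ is stationary, this gives $\mathbb E|Q^{ab}(t+u,s+u)-Q^{ab}(t,s)|^2=0$. ∎

### 5.3. Proof of Proposition 5.2

By Cauchy–Schwarz, the expectation inside the integral is bounded uniformly in $N$ and $t$. It therefore suffices to prove, for $k\ge0$ and $t\ge0$, that
$$\mathbf E\Big[\frac1N\sum_{i,j}U_k(J)_{ij}\big\langle P\,\mathrm i[S_i^a(t),S_j^b]\big\rangle\Big]\to\mathbb E\big[F(Q)\,(R^{*(k+1)})^{ab}(t)\big], \tag{5.5}$$
where $*$ denotes matrix convolution on $[0,\infty)$. For $k=0$ this is Proposition 5.1, so let $k\ge1$.

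#### Step 1. Reduction to One Path

Let $(T_k)_{ij}$ be the sum of $J_{i_0i_1}\cdots J_{i_{k-1}i_k}$ over distinct sites $i=i_0,\ldots,i_k=j$.

A walk of length less than $k$ cannot cover the $k$ edges of such a path. A walk of length $k$ from $j$ to $i$ covers them only if it retraces the path. Since $U_k$ is monic, both $N^{-1}\mathbf E\,\mathrm{Tr}[U_k(J)T_k]$ and $N^{-1}\mathbf E\,\mathrm{Tr}[T_k^2]$ tend to $1$. So does $N^{-1}\mathbf E\,\mathrm{Tr}[U_k(J)^2]$, by orthonormality. Hence
$$N^{-1}\mathbf E\,\mathrm{Tr}\big[(U_k(J)-T_k)^2\big]\to0.$$

Theorem 2.4 gives $N^{-1}\sum_{i,j}\mathbf E|\langle P[S_i^a(t),S_j^b]\rangle|^2\le C$. By Cauchy–Schwarz, we may thus replace $U_k(J)$ by $T_k$ in (5.5).

All paths contribute equally. Relabel the sites of one path as $0,\ldots,k$, and let $e_l=\{l-1,l\}$. By Gaussian integration by parts, the left side of (5.5) equals
$$\mathbf E\Big[\partial_{J_{e_1}}\cdots\partial_{J_{e_k}}\big\langle P\,\mathrm i[S_0^a(t),S_k^b]\big\rangle\Big]+o(1). \tag{5.6}$$
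Each derivative inserts one jump, so the derivatives are bounded by (2.2).

#### Step 2. Only One Ordering of the Jumps Survives

Expand $P$ as an average of words. The words that meet the path form a fraction $O(1/N)$, and we discard them.

A derivative in (5.6) falls either on the Gibbs state or on an evolved operator. For a deterministic $X$, Duhamel's formula gives
$$\partial_{J_e}X(t)=\int_0^t\mathrm i[X(t),A_e(s)]\,ds.$$
The derivative in $r$ distinct edges is a sum over their orderings $f_1,\ldots,f_r$. For $t\ge0$, the summands are
$$\int_{t>s_1>\cdots>s_r>0}\mathrm i^r\big[\cdots[X(t),A_{f_1}(s_1)],\cdots,A_{f_r}(s_r)\big]\,d\mathbf s,$$
and negative $t$ is similar.

Derivatives of the Gibbs state add jumps at imaginary times and multiply by further bounded expectations. So negligible operators contribute $o(1)$ to (5.6), however many derivatives fall on the state. We may therefore compute as if different sites commuted at all real times.

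Any derivative of $P$ then vanishes. The commutator of a derivative of $S_0^a(t)$ with $S_k^b$ vanishes unless the nested commutator uses all the edges, in the order $e_1,\ldots,e_k$. In that case no derivative is left for the state, and (5.6) equals
$$\sum_{c_1,\ldots,c_k}\int_{t>s_1>\cdots>s_k>0}\omega_N\Big(P\prod_{l=0}^k\mathrm i\big[S_l^{c_l}(s_l),S_l^{c_{l+1}}(s_{l+1})\big]\Big)d\mathbf s+o(1).$$
Here $(c_0,s_0)=(a,t)$ and $(c_{k+1},s_{k+1})=(b,0)$. By exchangeability of the sites, each factor may be replaced by its site average at a cost $O(1/N)$. Proposition 5.1 now gives (5.5). ∎

### 5.4. Proof of Proposition 5.3

Suppose first that $p>0$ on $[-2,2]$. Let $F$ be a real polynomial in the real and imaginary parts of finitely many values of $Q$. Represent it by a Hermitian polynomial $P$ in the site averages. Put $B_i=\sum_au_aS_i^a$ and $X_v=P\sum_iv_iB_i$.

By (2.1),
$$\mathrm{Re}\int_0^\infty e^{-zt}\,\mathrm i\big\langle[X_v^\dagger(t),X_v]\big\rangle\,dt=\int\frac{E(1-e^{-\beta E})}{z^2+E^2}\,\nu_{X_v}(dE)\ge0. \tag{5.7}$$
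We shall multiply this by $p(\lambda_v)/N$ and sum over $v$.

For uniformly bounded families $x=(x_i)$ and $y=(y_i)$ of random operators, define
$$\mathcal B(x,y)=\mathbf E\Big[\frac1N\sum_{i,j}p(J)_{ij}\langle x_i^\dagger y_j\rangle\Big],\qquad\|x\|_*^2=\frac1N\sum_i\omega_N(x_i^\dagger x_i).$$
Then $|\mathcal B(x,y)|\le C\min(\|x\|_*,\|y\|_*)$ and $\mathcal B(Px,y)=\mathcal B(x,Py)$.

By Theorem 2.4, both $P(s)$ and $P^2$ commute with the family $B(t)$ up to $o(1)$ in $\|\cdot\|_*$. By Proposition 5.1, $\omega_N((P(s)-P)^2)\to0$. Hence $P(s)B(t)$ and $B(t)P(s)$ both equal $PB(t)+o(1)$ in $\|\cdot\|_*$. It follows that
$$\begin{aligned}
\mathbf E\Big[\frac1N\sum_vp(\lambda_v)\big\langle[X_v^\dagger(t),X_v]\big\rangle\Big]
&=\mathcal B\big(P(t)B(t),PB\big)-\mathcal B\big(BP,B(t)P(t)\big)\\
&=\mathcal B\big(B(t)P^2,B\big)-\mathcal B\big(BP^2,B(t)\big)+o(1)\\
&=\mathbf E\Big[\frac1N\sum_{i,j}p(J)_{ij}\big\langle P^2[B_i(t),B_j]\big\rangle\Big]+o(1).
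\end{aligned}$$
All these quantities are bounded uniformly in $t$. Moreover, all $p(\lambda_v)$ are positive with probability tending to one. So (5.7) and Proposition 5.2 give
$$\mathbb E\big[F(Q)^2\,u^{\mathsf T}\mathcal L_z(p)u\big]\ge0.$$
The real polynomials $F$ are dense in $L^2$, and $\mathcal L_z(p)$ is bounded. Thus $u^{\mathsf T}\mathcal L_z(p)u\ge0$ almost surely. We apply this to all $u$ and $p$ with rational coefficients, and conclude by continuity in each fixed degree. ∎

## 6. Proofs of Theorems 3.2 and 3.3: Spin-Glass Order

### 6.1. Proof Outline

Define a measure on pairs $(\lambda,E)$ by
$$m_N=\mathbf E\Big[\frac1N\sum_{v,a}\delta_{\lambda_v}\otimes\nu_{S_v^a}\Big].$$
By (5.4), $\int E^2dm_N\le C$, and all moments in $\lambda$ are bounded as well.

It suffices to prove the lower bounds along a further subsequence of any given subsequence. We may thus assume that Proposition 5.1 holds, and that $m_N$ converges weakly to a measure $m$ on $[-2,2]\times\mathbb R$. Put
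$$\mathsf s=\int dm=\lim\sum_a\omega_N\big((S_1^a)^2\big),\qquad\mathsf e=\int\lambda\,dm=\lim\sum_a\omega_N(S_1^ah_1^a),$$
$$\mathsf c=\int2E\tanh(\beta E/2)\,dm=\lim\sum_a\omega_N\big([S_1^a,[H,S_1^a]]\big).$$
We also set
$$\mathsf b=-\mathbb E\,\mathrm{Tr}[R(0)^2],\qquad\mathsf w=m(\{E=0\}).$$
Since $R(0)$ is real and antisymmetric, $\mathsf b\ge0$.

Finally, by Bochner's theorem, $Q^{ab}(t)=\int e^{-\mathrm itE}\mu^{ab}(dE)$ for $1\le a,b\le n$, where $\mu$ is a random measure with positive semidefinite values. Write $\mu_0=\mu(\{0\})$. The $E$-marginal of $m$ is $\mathbb E\,\mathrm{Tr}[\mu]$, so $\mathsf w=\mathbb E\,\mathrm{Tr}[\mu_0]$.

The first lemma below bounds the weight at nonzero frequencies. The second turns the remaining weight into order.

**Lemma 6.1.** Let $f\ge0$ be continuous on $[-2,2]$, and define
$$K=\frac1{4\pi}\int_{-2}^2f(\lambda)\sqrt{2+\lambda}\,d\lambda,\qquad K'=\frac1{4\pi}\int_{-2}^2\lambda f(\lambda)\sqrt{2+\lambda}\,d\lambda.$$
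For every $\theta>0$,
$$\int_{E\ne0}f(\lambda)\,dm\le\frac{\mathsf cK-\mathsf bK'}{2\theta}+\frac{n\theta K}2+\frac n\beta\int\frac{f(\lambda)}{2-\lambda}\,\varrho(d\lambda).$$

**Lemma 6.2.** One has
$$\liminf_Nq_N(\beta)\ge\mathbb E\,\mathrm{Tr}[\mu_0^2]-\frac{2\mathsf s}\beta\ge\frac{\mathsf w^2}n-\frac{2\mathsf s}\beta.$$

### 6.2. Proof of Lemma 6.1

Write $\tau=\tanh(\beta E/2)$. By (2.1) and Proposition 5.2,
$$\int p(\lambda)\frac{2E\tau}{z^2+E^2}\,dm=\mathbb E\,\mathrm{Tr}[\mathcal L_z(p)]. \tag{6.1}$$
Letting $z\to0$ and using (5.3), we obtain an inequality between measures in $\lambda$:
$$\int_{E\ne0}\frac{2\tau}E\,m(d\lambda,dE)\le\frac n{2-\lambda}\,\varrho(d\lambda). \tag{6.2}$$

Next, multiply (6.1) by $z^2$ and let $z\to\infty$. The matrices $z\chi(z)$ are bounded and converge to $R(0)$. Hence $\int U_k(\lambda)\,2E\tau\,dm$ equals $\mathsf c$ for $k=0$, equals $-\mathsf b$ for $k=1$, and vanishes for $k\ge2$. That is,
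$$\int2E\tau\,m(d\lambda,dE)=(\mathsf c-\mathsf b\lambda)\,\varrho(d\lambda). \tag{6.3}$$

The inequality $\coth x\le1+1/x$ for $x>0$ and the arithmetic–geometric mean inequality give
$$1\le\frac{2E\tau}{4\Omega}+\Big(\frac\Omega4+\frac1\beta\Big)\frac{2\tau}E\qquad\text{for all }E\ne0,\ \Omega>0.$$
Choose $\Omega=\theta\sqrt{2-\lambda}$, which is positive $m$-almost everywhere on $\{E\neq0\}$ by (6.2). Multiply by $f$ and integrate, using (6.2) and (6.3). ∎

### 6.3. Proof of Lemma 6.2

Let $A=A_{12}$. Duhamel's formula gives $\partial_{J_{12}}\langle A\rangle=\beta\big((A,A)-\langle A\rangle^2\big)$, where
$$(A,A)=\int\frac{\tanh(\beta E/2)}{\beta E/2}\,\nu_A(dE).$$
We have $(N-1)\mathbf E[J_{12}\langle A\rangle]\to\mathsf e\le2\mathsf s$. Gaussian integration by parts therefore yields
$$q_N(\beta)\ge\mathbf E(A,A)-2\mathsf s/\beta-o(1). \tag{6.4}$$

By Theorem 2.4, exchangeability and Proposition 5.1,
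$$\omega_N(A(t)A)\to\mathbb E\sum_{a,b=1}^nQ^{ab}(t)^2.$$
So $\mathbf E\nu_A$ converges weakly to the sum of convolutions $\mathbb E\sum_{a,b}\mu^{ab}*\mu^{ab}$. The limit of $\mathbf E(A,A)$ is at least the mass of this measure at zero, which is
$$\mathbb E\sum_E\mathrm{Tr}\big[\mu(\{E\})\,\mu(\{-E\})^{\mathsf T}\big]\ge\mathbb E\,\mathrm{Tr}[\mu_0\mu_0^{\mathsf T}].$$
The inequality holds because each summand is the trace of a product of two positive semidefinite matrices.

We claim that $\mu_0=\mu_0^{\mathsf T}$. As $z\to0$ through the rationals, $z\chi(z)\to-2\,\mathrm{Im}\,\mu_0$ entrywise. By (5.2), this real antisymmetric matrix has spectral radius zero, so it vanishes.

With (6.4), this proves the first inequality of the lemma. The second follows from $\mathrm{Tr}[\mu_0^2]\ge(\mathrm{Tr}[\mu_0])^2/n$ and Jensen's inequality. ∎

### 6.4. Proof of Theorem 3.2

#### Step 1. The Sum Rule

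Here $n=3$ and $\mathsf s=S(S+1)$. The identity $\sum_a[S^a,[S^a,S^b]]=2S^b$ gives $\mathsf c=2\mathsf e$.

Let $M^a=Q^{a0}(0)$ be the limit of $\bar S^a$, and let $\eta=\mathbb E|M|^2\le\mathsf s$. The spin commutation relations give $R^{ab}(0)=-\sum_c\epsilon_{abc}M^c$, so $\mathsf b=2\eta$.

Take $f(\lambda)=(1+\lambda)_+$. With $x=2+\lambda$,
$$K=\frac1{4\pi}\int_1^4(x-1)\sqrt x\,dx=\frac{29}{15\pi},\qquad K'=\frac1{4\pi}\int_1^4(x-1)(x-2)\sqrt x\,dx=\frac{221}{105\pi}>K.$$
Since $f\le\frac34(2+\lambda)$ and $\int(2-\lambda)^{-1}d\varrho=1$, we also have $\int\frac f{2-\lambda}\,d\varrho\le\frac94$. Lemma 6.1 with $\theta=K$ gives
$$\int_{E\ne0}(1+\lambda)\,dm\le\mathsf e-\eta+\frac32K^2+\frac{27}{4\beta}.$$
The integral of $1+\lambda$ over all frequencies is $\mathsf s+\mathsf e$, and $\frac32K^2=\frac{841}{150\pi^2}$. The unknown energy $\mathsf e$ therefore cancels, leaving
$$\int_{E=0}(1+\lambda)\,dm\ge\kappa_S+\eta-\frac{27}{4\beta}. \tag{6.5}$$
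The left side is at most $3\mathsf w$. Lemma 6.2 now gives (3.1).

#### Step 2. Removing the Uniform Magnetization

Define $\tilde m_N$ as $m_N$, but with $\tilde S_i=S_i-\bar S$ in place of $S_i$. Pass to a subsequence along which it has a weak limit $\tilde m$.

Since $\bar S$ commutes with $H$, the difference $m_N-\tilde m_N$ is supported on $\{E=0\}$. Its total mass is $\omega_N(\bar S^2)$. Therefore
$$\tilde{\mathsf w}:=\tilde m(\{E=0\})=\mathsf w-\eta.$$
Its first moment in $\lambda$ is
$$\mathbf E\Big[\frac1N\sum_{i,j}J_{ij}\big(2\langle\tilde S_i\cdot\bar S\rangle+\langle\bar S^2\rangle\big)\Big]. \tag{6.6}$$
The second term of (6.6) tends to zero, because $N^{-1}\sum_{i,j}J_{ij}$ has variance $O(1/N)$.

In the first term we may replace $\tilde S_i$ by its block-diagonal part with respect to the eigenspaces of $H$. By Cauchy–Schwarz, that term is at most
$$2\,\mathbf E\big[\|J\|^2\langle\bar S^2\rangle\big]^{1/2}\ \tilde m_N(\{E=0\})^{1/2}.$$
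As $\{E=0\}$ is closed, the upper limit of this expression is at most $4\sqrt{\mathsf s\tilde{\mathsf w}}$. The left side of (6.5) is thus at most $\eta+3\tilde{\mathsf w}+4\sqrt{\mathsf s\tilde{\mathsf w}}$, and so
$$3\tilde{\mathsf w}+4\sqrt{\mathsf s\tilde{\mathsf w}}\ge\kappa_S-\frac{27}{4\beta}.$$
For large $\beta$, this bounds $\tilde{\mathsf w}$ below by a positive constant that depends only on $S$.

The matrix function $Q^{ab}(t)-M^aM^b$ is positive-definite, being the limit of the site averages built from $\tilde S_i$. Hence $\tilde\mu_0=\mu_0-MM^{\mathsf T}$ is positive semidefinite, and $\mathbb E\,\mathrm{Tr}[\tilde\mu_0]=\tilde{\mathsf w}$. It follows that
$$\mathbb E\,\mathrm{Tr}[\mu_0^2]\ge\mathbb E|M|^4+\tilde{\mathsf w}^2/3.$$

By exchangeability, the expectation in (3.2) equals $q_N(\beta)-\mathbf E[\langle\bar S^2\rangle^2]+o(1)$. Moreover,
$$\mathbf E[\langle\bar S^2\rangle^2]\le\omega_N\big((\bar S^2)^2\big)\to\mathbb E|M|^4.$$
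By Lemma 6.2, the lower limit in (3.2) is at least $\tilde{\mathsf w}^2/3-2\mathsf s/\beta$. This proves (3.2). ∎

### 6.5. Proof of Theorem 3.3

For the XY model, $n=2$ and $S\le\mathsf s\le S(S+1)$. For $b=1,2$ we have $\sum_{a\le2}[S^a,[S^a,S^b]]=S^b$, so $\mathsf c=\mathsf e$. Apply Lemma 6.1 with $f=(1+\lambda)_+$ and $\theta=K/2$, and drop the nonpositive term containing $\mathsf b$. This gives
$$\mathsf s+\mathsf e\le3\mathsf w+\mathsf e+\frac{K^2}2+\frac9{2\beta},\qquad\frac{K^2}2=\frac{841}{450\pi^2}.$$

For the transverse-field model, $n=\mathsf s=1$ and $\mathsf b=0$. Also $\mathsf c=4\Gamma\lim\omega_N(\sigma_1^x)\le4\Gamma$. Apply Lemma 6.1 with $f=1$, for which $K=4/(3\pi)$, and with $\theta=2\sqrt\Gamma$. This gives
$$1-\mathsf w\le\frac{8\sqrt\Gamma}{3\pi}+\frac1\beta.$$
In both cases Lemma 6.2 completes the proof. ∎

## 7. Proof of Proposition 3.4: High Temperature

We use the straight contour of length $\beta$. Fix an operator $Y$ of norm at most one on site $1$, placed at parameter $0$. For an elementary marking $W$ supported on a set $I$ of sites with $1\notin I$, put
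$$\mathrm{Cov}_\Lambda(W)=\langle W,Y\rangle_\Lambda-\langle W\rangle_\Lambda\langle Y\rangle_\Lambda,\qquad\delta=\sup_{\Lambda,I,W}2^{-|I|}\,\mathbf E|\mathrm{Cov}_\Lambda(W)|^2\le4.$$

Take $\Lambda'=\Lambda\setminus I$ and $r=|I|$, so that $|\mathcal E|\le rN$. Since $Z_\Lambda\ge Z_{\Lambda'}$,
$$|\mathrm{Cov}_\Lambda(W)|\le Z_{\Lambda'}^{-2}\,\big|[W,Y]_\Lambda[\varnothing]_\Lambda-[W]_\Lambda[Y]_\Lambda\big|.$$
Square this and apply Proposition 2.3 with four contours. Write each jump as a sum of products of one-site marks.

The sites of $I$ are decoupled in $H_{\Lambda'}$, so their marks give a bounded factor common to both terms of the difference. Let $V$ and $V'$ be the normalized new marks outside $I$ on the first two contours. What remains of the difference is
$$\langle V,Y\rangle_{\Lambda'}\langle V'\rangle_{\Lambda'}-\langle V\rangle_{\Lambda'}\langle V',Y\rangle_{\Lambda'}=\mathrm{Cov}_{\Lambda'}(V)\langle V'\rangle_{\Lambda'}-\langle V\rangle_{\Lambda'}\mathrm{Cov}_{\Lambda'}(V').$$
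The last two contours give a factor of the same form.

These factors vanish when there are no jumps. With $k$ pairs of jumps, the new marks occupy at most $k$ sites outside $I$. If none of them is site $1$, each factor has second moment at most $4\cdot2^k\delta$. At most $kr(rN)^{k-1}$ edge sequences touch site $1$. Hence, with $C$ independent of $\beta$ and $r$,
$$\mathbf E|\mathrm{Cov}_\Lambda(W)|^2\le\sum_{k\ge1}\frac{(C\beta^2r)^k}{k!}\Big(\delta+\frac1N\Big)=\big(e^{C\beta^2r}-1\big)\Big(\delta+\frac1N\Big).$$

For small $\beta$ we have $\sup_r2^{-r}(e^{C\beta^2r}-1)\le\frac12$, and so $\delta\le1/N$. In each of the three models, $\langle S_i^a\rangle=0$ by a global spin symmetry. Therefore $q_N(\beta)\le C/N$. ∎
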